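\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Transport in Lipschitz and Besov spaces]{Uniqueness for the transport equation in Lipschitz and Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much smoothness in $L_p$ a divergence-free vector field must have for bounded solutions of the transport equation to be unique. We prove:
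\begin{enumerate}
\item A necessary and sufficient condition on the $L_p$-modulus of continuity, $1<p\le\infty$, which is Osgood's condition for $p=\infty$ and is strictly stronger for every finite $p$;
\item Complete lists, endpoints included, of the Lipschitz spaces $\Lip^{(1,-b)}_{p,q}$, $1<p\le\infty$, and the Besov spaces $B^{1,-b}_{p,q}$, $1\le p\le\infty$, that guarantee uniqueness;
\item Continuous counterexamples beyond these thresholds in every dimension $d\ge2$, autonomous when $d\ge3$.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The transport equation
\begin{equation}\label{TE}
\partial_t\theta+u\cdot\nabla\theta=0\quad\text{in }(0,1)\times\T^d,\qquad \theta(0,\cdot)=\theta_0,\qquad \dv u=0,
\end{equation}
has a unique bounded solution under either of two classical hypotheses. Both are bounds of the form
\begin{equation}\label{Mod}
\|u(t,\cdot+h)-u(t,\cdot)\|_{L_p(\T^d)}\le c(t)\,\Omega(|h|),\qquad c\in L_1(0,1).
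\end{equation}
In the first, $p=\infty$ and $\Omega$ satisfies Osgood's condition $\int_0\dd r/\Omega(r)=\infty$. In the second, due to DiPerna and Lions \cite{DL} and, for $p=1$, to Ambrosio \cite{Amb}, $p$ is arbitrary and $\Omega(r)=r$. Uniqueness can fail for fields of fractional smoothness below one \cite{DL,Dep}. The problem is to locate the exact boundary: for which pairs $(p,\Omega)$ does \eqref{Mod} imply uniqueness?

The case $p=\infty$ was completed only recently. After the work of Elgindi and Liss \cite{EL} and of Colombo and Kumar \cite{CK}, Liss, Luan and Tan \cite{LLT} showed that bounded solutions need not be unique for any concave non-Osgood modulus. For finite $p$, De Philippis and Franchi \cite{DF} asked how far the DiPerna--Lions theory extends to fields with ``$\Omega$ derivatives in $L_p$''. They proved uniqueness under the pointwise condition
\begin{equation}\label{Haj}
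|u(t,x)-u(t,y)|\le\Omega(|x-y|)\,(g(t,x)+g(t,y)),\qquad g\in L_1(0,1;L_p),
\end{equation}
for bounded $u$, $1<p<\infty$, and an Osgood modulus $\Omega$ subject to a mild growth restriction. Flows under \eqref{Haj} had been constructed by Li and Luo \cite{LL}; see also \cite{FJ}. Condition \eqref{Haj} asks for one function $g$ that serves all scales, and it does not follow from \eqref{Mod}. To our knowledge, no sharp condition on the integral modulus \eqref{Mod} was known for any finite $p$, and the threshold in the Besov scale was not known either.

We solve the first problem for $1<p\le\infty$ and the second for $1\le p\le\infty$. Let $d\ge2$. Call $X$ a \emph{uniqueness space} if \eqref{TE} has at most one bounded solution for every divergence-free $u\in L_1(0,1;X)$ and every bounded $\theta_0$. The results fall into three parts.

First, let $\Lip^\Omega_p$ be the space defined by \eqref{Mod}, and let $1/p+1/p'=1$. For $1<p\le\infty$ we show that $\Lip^\Omega_p$ is a uniqueness space if and only if
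\begin{equation}\label{Op}
\int_0^{1/2}\frac{(r|\log r|)^{p'-1}}{\Omega(r)^{p'}}\dd r=\infty
\end{equation}
(Theorem \ref{OptLip}). For $p=\infty$ this is Osgood's condition, and we recover the non-uniqueness theorem of \cite{LLT}. For
\[
\Omega(r)=r\,|\log r|\,(\log|\log r|)^a
\]
it reads $a\le1-1/p$, whereas Osgood's condition reads $a\le1$. Thus a log-Lipschitz bound in any $L_p$, $p>1$, is enough for uniqueness, but the $L_p$ version of Osgood's theorem is false for every finite $p$. For the logarithmic Lipschitz spaces with $1<p\le\infty$ we obtain
\begin{equation}\label{IntroLip}
\Lip^{(1,-b)}_{p,q}\text{ is a uniqueness space}\iff b\le1+\frac1q.
\end{equation}

Second, for $1\le p\le\infty$ and $0<q\le\infty$ we prove that
\begin{equation}\label{IntroBes}
B^{1,-b}_{p,q}\text{ is a uniqueness space}\iff b\le1+\frac1q-\frac1{\min\{2,p,q\}},
\end{equation}
where the inequality must be strict if $(p,q)=(1,\infty)$ (Theorem \ref{OptBes}). This gives information beyond Osgood's theorem even for $p=\infty$. The space $B^{1,-b}_{\infty,\infty}$ lies in an Osgood class only for $b\le0$, yet uniqueness persists exactly up to $b=1/2$. The case $p=1$ is related to earlier work. Bouchut and Crippa \cite{BC} treated gradients that are singular integrals of $L_1$ functions, and Nguyen \cite{Ng} showed that flows need not be unique for singular integrals of measures. Logarithmic commutator estimates involving Besov norms of $\nabla u$ appear in \cite{BJ}.

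Third, all the negative statements come from one construction (Theorem \ref{Constr}). The fields are continuous, belong to $L_\infty(0,1;X)$, and do not depend on time if $d\ge3$.

We do not settle the case of $\Lip^\Omega_1$. It is tied to the cost of mixing by $BV$ fields, for which the logarithmic lower bound valid when $p>1$ breaks down \cite{BRC}.

The idea behind the proofs comes from Dom\'inguez, Haroske and Tikhonov \cite{DHT}. They treat Lipschitz spaces as limiting interpolation spaces,
\begin{equation}\label{LimInt}
\Lip^{(1,-b)}_{p,q}=(L_p,W^1_p)_{(1,-b),q},
\end{equation}
in order to transfer properties of Sobolev spaces to them. In particular, for $1<p<\infty$ they represent a Lipschitz function as a sum of Sobolev functions, the $k$th of which carries about $2^k$ consecutive dyadic frequencies \cite[Theorem 6.3]{DHT}. The natural scales are therefore
\[
r_k=2^{-2^k},\qquad k\ge0,
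\]
and between $r_k$ and $r_{k-1}$ a field satisfying \eqref{Mod} acts as a single Sobolev field of norm $L_k=\Omega(r_k)/r_k$. We transfer the Sobolev estimate of Crippa and De Lellis \cite{CDL} to each of these ranges. This grouping matters: if $\Omega(r)=r|\log r|^a$, deducing \eqref{Haj} by summation over dyadic scales requires $a<1-1/p$, while the true range is $a\le1$.

The same picture explains \eqref{Op}. To separate two particles from $r_k$ to $r_{k-1}$ in time $T_k$, one needs a gradient of size $2^k/T_k$. If different particles do this at different times, that gradient occupies only a fraction $T_k$ of the space, and its $L_p$ norm is $2^kT_k^{-1/p'}$. This suggests $T_k=(2^k/L_k)^{p'}$, and \eqref{Op} says that $\sum T_k=\infty$.

Section 2 contains the background and Section 3 some auxiliary estimates. Uniqueness is proved in Section 4. The counterexamples are built in Section 5 and applied in Section 6.

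\section{Preliminaries}

\subsection{Function spaces}
All spaces are on $\T^d=\R^d/\Z^d$, $d\ge2$. We write $|x-y|$ for the geodesic distance and $\|\cdot\|_p$ for the norm of $L_p(\T^d)$. The notation $F\lesssim G$ means $F\le CG$ with $C$ independent of the essential variables, and $F\asymp G$ means $F\lesssim G\lesssim F$. Let
\[
\omega_1(f,r)_p=\sup_{|h|\le r}\|f(\cdot+h)-f\|_p .
\]
A \emph{majorant} is a function $\Omega:(0,1]\to(0,\infty)$ such that $\Omega(r)/r$ is non-increasing. Every concave modulus of continuity is a majorant. The spaces $\Lip^\Omega_p$, $\Lip^{(1,-b)}_{p,q}$ and $B^{1,-b}_{p,q}$ are defined by the quasi-norms
\begin{align*}
\|f\|_{\Lip^\Omega_p}&=\|f\|_p+\sup_{0<r\le1}\frac{\omega_1(f,r)_p}{\Omega(r)},\\
\|f\|_{\Lip^{(1,-b)}_{p,q}}&=\|f\|_p+\Big(\int_0^1\Big(\frac{\omega_1(f,r)_p}{r(1-\log r)^{b}}\Big)^q\frac{\dd r}{r}\Big)^{1/q},\\
\|f\|_{B^{1,-b}_{p,q}}&=\Big(\sum_{j=0}^\infty\big(2^j(1+j)^{-b}\|P_jf\|_p\big)^q\Big)^{1/q},
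\end{align*}
with suprema if $q=\infty$. Here $P_j$ are the usual smooth Littlewood--Paley projections. In the second line it is always understood that $b>1/q$ ($b\ge0$ if $q=\infty$); in the third, $b\in\R$.

Put $\Omega_a(r)=r(1-\log r)^a$. Since $\omega_1(f,r)_p/r\le2\,\omega_1(f,s)_p/s$ for $s\le r$, direct integration gives
\begin{equation}\label{Sandwich}
\Lip^{(1,-b)}_{p,q}\hookrightarrow\Lip_p^{\Omega_{b-1/q}},\qquad
\Lip_p^{\Omega_a}\hookrightarrow\Lip^{(1,-b)}_{p,q}\quad\text{if }0\le a<b-1/q.
\end{equation}

\subsection{Limiting interpolation}
Formula \eqref{LimInt} expresses the fact that the $K$-functional of the couple $(L_p,W^1_p)$ is equivalent to $r\|f\|_p+\omega_1(f,r)_p$. We use the decomposition that realizes it. If $f_r$ is the convolution of $f$ with a standard mollifier of radius $r$, then
\begin{equation}\label{Real}
\|f-f_r\|_p+r\|\nabla f_r\|_p\lesssim\omega_1(f,r)_p,\qquad1\le p\le\infty.
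\end{equation}
We also need the periodic case of \cite[Theorem 4.1]{DHT}: for $1<p<\infty$, $0<q\le\infty$ and $b>1/q$,
\begin{equation}\label{DHTemb}
B^{1,-b+1/\min\{2,p,q\}}_{p,q}\hookrightarrow\Lip^{(1,-b)}_{p,q}.
\end{equation}

\subsection{The transport equation}\label{SecTE}
Vector fields are Borel functions of $(t,x)$, and $u\in L_1(0,1;X)$ means that $\int_0^1\|u(t)\|_X\dd t<\infty$. Solutions of \eqref{TE} are bounded distributional solutions of $\partial_t\theta+\dv(u\theta)=0$. We always take the representative that is weakly-$*$ continuous on the closed time interval.

If smooth divergence-free fields $u_n$ converge to $u$ in $L_1$, then a subsequence of the corresponding solutions converges weakly-$*$, at every time, to a solution for $u$. In particular, there is always a solution with $\|\theta(t)\|_2\le\|\theta_0\|_2$ for all $t$.

We use Ambrosio's superposition principle \cite[Theorem 3.4]{AC}. If $u\in L_1((0,1)\times\T^d)$ and $\theta\ge0$ is a bounded solution, then there is a finite measure $Q$ on $C([0,1];\T^d)$, concentrated on absolutely continuous solutions of $\dot\gamma=u(t,\gamma)$, whose image under $\gamma\mapsto\gamma(t)$ is $\theta(t,x)\dd x$ for every $t$. We say that $Q$ \emph{represents} $\theta$.

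\section{Pointwise and summation lemmas}

Our first two lemmas produce a single function that controls all difference quotients above a given scale.

\begin{lem}\label{PointP}
Let $1<p\le\infty$, $f\in L_p$ and $0<r\le1$. There is $G\ge0$ with $\|G\|_p\lesssim\omega_1(f,r)_p/r$ such that
\begin{equation}\label{Point}
|f(x)-f(y)|\le|x-y|\,(G(x)+G(y))\qquad\text{whenever }|x-y|\ge r.
\end{equation}
\end{lem}

\begin{proof}
Let $M$ be the Hardy--Littlewood maximal operator. The smooth function $f_r$ satisfies
\[
|f_r(x)-f_r(y)|\le C|x-y|\big(M|\nabla f_r|(x)+M|\nabla f_r|(y)\big)
\]
for all $x,y$; see \cite{Haj}. Take $G=CM|\nabla f_r|+|f-f_r|/r$, and apply \eqref{Real} and the maximal theorem.
\end{proof}

\begin{lem}\label{Point1}
Let $f\in L_1$ and $n\in\N$. Then \eqref{Point} holds with $r=2^{-n}$ and a function $G\ge0$ such that
\[
\|G\|_1\lesssim\sum_{j=0}^\infty\min\{2^j,2^n\}\,\|P_jf\|_1 .
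\]
\end{lem}

\begin{proof}
Put $g_j(x)=2^j|P_jf(x)|+\sup_{|z-x|\le2^{-j}}|\nabla P_jf(z)|$. Treating $|x-y|\le2^{-j}$ and $|x-y|>2^{-j}$ separately, we get
\[
|P_jf(x)-P_jf(y)|\le|x-y|(g_j(x)+g_j(y))\qquad\text{for all }x,y.
\]
The function $P_jf$ is reproduced by convolution with a fixed Schwartz function dilated to the scale $2^{-j}$. Hence
\[
g_j(x)\lesssim2^j\int_{\R^d}2^{jd}(1+2^j|y|)^{-d-1}|P_jf(x-y)|\dd y,
\]
and so $\|g_j\|_1\lesssim2^j\|P_jf\|_1$. Take $G=\sum_{j\le n}g_j+2^n|f-\sum_{j\le n}P_jf|$.
\end{proof}

In both lemmas $G$ is explicit. It is therefore jointly measurable when $f$ depends measurably on time. The next lemma will be used to estimate the counterexamples.

\begin{lem}\label{Synth}
Let $1\le p\le\infty$ and $f=\sum_{j\ge0}f^j$ in $L_p$, where $\|\nabla^lf^j\|_p\le2^{(l-1)j}\beta_j$ for $l=0,1,2$. Then
\begin{align}
\omega_1(f,r)_p&\lesssim\sum_j\min\{r,2^{-j}\}\,\beta_j,\label{Synth1}\\
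\|f\|_{B^{1,-b}_{p,q}}&\lesssim\big\|\big((1+j)^{-b}\beta_j\big)_j\big\|_{\ell_q},\qquad b\in\R,\quad0<q\le\infty.\label{Synth2}
\end{align}
\end{lem}

\begin{proof}
The first estimate follows from $\omega_1(f^j,r)_p\le\min\{r\|\nabla f^j\|_p,2\|f^j\|_p\}$. For the second, we have $\|P_mf^j\|_p\lesssim\|f^j\|_p$, and also $\|P_mf^j\|_p\lesssim4^{-m}\|\nabla^2f^j\|_p$ if $m\ge1$. Therefore $2^m\|P_mf\|_p\lesssim\sum_j2^{-|m-j|}\beta_j$. Convolution with $(2^{-|j|})$ is bounded on $\ell_q$ with any power weight.
\end{proof}

Finally, we discretize \eqref{Op}. Given a majorant $\Omega$, set
\[
L_k=\frac{\Omega(r_k)}{r_k},\qquad\lambda_k=\frac{2^k}{L_k}.
\]

\begin{lem}\label{Discr}
Let $1<p\le\infty$. Then \eqref{Op} holds if and only if $\sum_k\lambda_k^{p'}=\infty$.
\end{lem}

\begin{proof}
The integrand equals $(r|\log r|/\Omega(r))^{p'}(r|\log r|)^{-1}$. On $(r_{k+1},r_k]$ we have $|\log r|\asymp2^k$ and $L_k\le\Omega(r)/r\le L_{k+1}$, and the integral of $(r|\log r|)^{-1}$ is $\log2$. So this interval contributes between $c\lambda_{k+1}^{p'}$ and $C\lambda_k^{p'}$.
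\end{proof}

\section{Uniqueness theorems}

\subsection{A general criterion}
The following statement is a variant of the Lagrangian method of \cite{CDL,LL} in which each range of scales has its own maximal function.

\begin{prop}\label{Crit}
Let $u\in L_1((0,1)\times\T^d)$ be divergence-free. Let $G_k\ge0$, $k\ge1$, be Borel functions such that, for a.e.\ $t$,
\[
|u(t,x)-u(t,y)|\le|x-y|\,(G_k(t,x)+G_k(t,y))\qquad\text{whenever }|x-y|\ge r_k.
\]
Assume that for every $K\ge1$
\begin{equation}\label{Cap}
\inf\int_0^1\!\int_{\T^d}\max_{k\ge K}\,c_k2^{-k}G_k\dd x\dd t=0,
\end{equation}
where the infimum is over finitely supported sequences $c_k\ge0$, $k\ge K$, with $\sum c_k=1$. Then \eqref{TE} has exactly one bounded solution for every $\theta_0\in L_\infty$. Moreover, $u$ has a unique measure-preserving flow $X_t$, defined a.e., and $\theta(t,X_t(x))=\theta_0(x)$.
\end{prop}

\begin{rem}
The criterion contains the uniqueness theorem of \cite{DF}. Under \eqref{Haj} one takes $G_k=L_kg$ and $c_k$ proportional to $\lambda_k$ on a long interval of indices. By Lemma \ref{Discr} with $p=\infty$, Osgood's condition means that $\sum\lambda_k=\infty$, which gives \eqref{Cap}.
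\end{rem}

\begin{proof}[Proof of Proposition \ref{Crit}]
\textsc{Step 1:} Let $\Pi$ be a finite measure on pairs $(\gamma,\tilde\gamma)$ of integral curves of $u$. Suppose that the laws of $\gamma(t)$ and $\tilde\gamma(t)$ are bounded by $B\dd x$ for all $t$, and that $\gamma(t_0)=\tilde\gamma(t_0)$ holds $\Pi$-a.e.\ for some $t_0$. We claim that $\gamma=\tilde\gamma$ $\Pi$-a.e.

Fix $K$ and an admissible sequence $(c_k)$, and put $H=\max_kc_k2^{-k}G_k$. Let $\Phi$ be the Lipschitz function with $\Phi(0)=0$,
\[
\Phi'(r)=\frac{c_k}{r\log(r_{k-1}/r_k)}=\frac{2}{\log2}\,\frac{c_k2^{-k}}{r}\qquad\text{for }r_k<r<r_{k-1},\quad k\ge K,
\]
and $\Phi'=0$ on $(r_{K-1},\infty)$. Then $\Phi=1$ on $[r_{K-1},\infty)$. The function $\delta(t)=|\gamma(t)-\tilde\gamma(t)|$ is absolutely continuous, and $|\delta'|\le|u(t,\gamma)-u(t,\tilde\gamma)|$ a.e. Since $\delta'=0$ a.e.\ on each level set of $\delta$, the corners of $\Phi$ play no role, and
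\[
|(\Phi\circ\delta)'(t)|\le3\big(H(t,\gamma(t))+H(t,\tilde\gamma(t))\big)\qquad\text{for a.e. }t.
\]
Integrating from $t_0$ and then with respect to $\Pi$, we get
\[
\Pi\Big\{\max_t\delta(t)\ge r_{K-1}\Big\}\le6B\int_0^1\!\int_{\T^d}H\dd x\dd t.
\]
By \eqref{Cap} the left-hand side is zero. The claim follows on letting $K\to\infty$.

\textsc{Step 2:} Let $\theta,\tilde\theta$ be bounded solutions with the same datum. Adding a constant, we may assume that they are non-negative. Represent them by $Q,\tilde Q$, and disintegrate these measures with respect to the initial point. Step 1 applies to
\[
\Pi=\int Q_x\otimes\tilde Q_x\,\theta_0(x)\dd x
\]
and gives $Q=\tilde Q$. Hence $\theta=\tilde\theta$.

\textsc{Step 3:} Let $Q$ represent the constant solution $1$, and disintegrate it with respect to $\gamma(t_0)$. Applying Step 1 to $\int Q_x\otimes Q_x\dd x$, we see that a.e.\ $Q_x$ is a Dirac mass. For $t_0=0$ this defines a measure-preserving flow $X$. For $t_0=t$ it shows that $X_t$ is invertible up to null sets. The flow is unique by Step 1. The image of $\theta_0\dd x$ under $X_t$ solves the equation and has density $\theta_0\circ X_t^{-1}$, so this density is the unique bounded solution.
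\end{proof}

\subsection{Vector fields in Lipschitz spaces}

\begin{thm}\label{UnLip}
Let $1<p\le\infty$ and let $\Omega$ be a majorant satisfying \eqref{Op}. Then the conclusions of Proposition \ref{Crit} hold for every divergence-free $u\in L_1(0,1;\Lip^\Omega_p)$. In particular, they hold for divergence-free $u\in L_1(0,1;\Lip^{(1,-b)}_{p,q})$ if $0<q\le\infty$ and $b\le1+1/q$.
\end{thm}

\begin{proof}
Lemma \ref{PointP} with $r=r_k$ gives functions $G_k$ with $\|G_k(t)\|_p\lesssim L_k\|u(t)\|_{\Lip^\Omega_p}$. Fix $K<K'$ and put
\[
S=\sum_{k=K}^{K'}\lambda_k^{p'},\qquad c_k=\frac{\lambda_k^{p'}}{S}\quad(K\le k\le K').
\]
Bounding the maximum by the $\ell_p$ norm, we obtain
\[
\Big\|\max_kc_k2^{-k}G_k(t)\Big\|_1\lesssim\|u(t)\|_{\Lip^\Omega_p}\,\big\|(c_k/\lambda_k)_k\big\|_{\ell_p}=\|u(t)\|_{\Lip^\Omega_p}\,S^{-1/p'}.
\]
By Lemma \ref{Discr}, $S\to\infty$ as $K'\to\infty$. This proves \eqref{Cap}. The last assertion follows from \eqref{Sandwich}, since $\Omega_a$ satisfies \eqref{Op} for $0\le a\le1$.
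\end{proof}

\subsection{Vector fields in Besov spaces}

\begin{thm}\label{UnBes}
Let $1\le p\le\infty$, $0<q\le\infty$ and $b\le1+1/q-1/\min\{2,p,q\}$, with strict inequality if $(p,q)=(1,\infty)$. Then the conclusions of Proposition \ref{Crit} hold for every divergence-free $u\in L_1(0,1;B^{1,-b}_{p,q})$.
\end{thm}

\begin{proof}
The spaces increase with $b$. We distinguish three cases.

\textsc{Case 1:} Let $p>1$. If $p<\infty$, then $B^{1,-b}_{p,q}\hookrightarrow\Lip^{(1,-1-1/q)}_{p,q}$ by \eqref{DHTemb}, and Theorem \ref{UnLip} applies. If $p=\infty$, we first use $B^{1,-b}_{\infty,q}\hookrightarrow B^{1,-b}_{2,q}$, which does not change the threshold.

\textsc{Case 2:} Let $p=1$ and $q<\infty$. We may assume that $b$ equals the threshold $\min\{1,1/q\}$. Put $a_j(t)=2^j(1+j)^{-b}\|P_ju(t)\|_1$. Lemma \ref{Point1} with $n=2^k$ gives functions $G_k$ such that
\[
2^{-k}\|G_k(t)\|_1\lesssim\frac1n\sum_j\min\{1,2^{n-j}\}(1+j)^b\,a_j(t).
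\]
The right-hand side is at most $C\|(a_j(t))\|_{\ell_q}$, uniformly in $n$. This follows from H\"older's inequality if $q\ge1$, and from $\ell_q\hookrightarrow\ell_1$ if $q<1$. It tends to zero as $n\to\infty$ for finitely supported sequences, and hence for all sequences in $\ell_q$. By dominated convergence, $2^{-k}\int_0^1\|G_k(t)\|_1\dd t\to0$. So \eqref{Cap} holds, with sequences supported at a single index.

\textsc{Case 3:} Let $p=1$, $q=\infty$ and $b<0$. Then $B^{1,-b}_{1,\infty}\hookrightarrow B^{1,0}_{1,s}$ for $1/|b|<s<\infty$, and Case 2 applies.
\end{proof}

\section{Lacunary shear flows}

We now construct a family of fields for which uniqueness fails. The parameters are a set $J_i$ of dyadic frequencies and a duration $\tau_i$ for each step $i$.

\begin{thm}\label{Constr}
Let $1\le p\le\infty$. Suppose that for all large $i$ we are given a non-empty set $J_i\subset\N\cap[i/4,i]$ and a number $\tau_i$, such that $\sum\tau_i<\infty$ and $\tau_i\ge i^{-N}$ for some fixed $N>0$. Put
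\begin{equation}\label{Beta}
\beta_j=\Big\|\big(\tau_i^{-1/p'}|J_i|^{-1/2}\big)_{\{i:\,j\in J_i\}}\Big\|_{\ell_p},
\end{equation}
with $\beta_j=0$ if no $J_i$ contains $j$. Then there is a continuous divergence-free field $u$ on $[0,1]\times\T^d$, independent of $t$ if $d\ge3$, with the following properties:
\begin{enumerate}[\upshape(i)]
\item Problem \eqref{TE} has two distinct bounded solutions with the same smooth datum.
\item Up to a constant vector, $u$ is a uniformly convergent sum $\sum_ju^j$ with
\begin{equation}\label{Blocks}
\sup_t\|\nabla^lu^j(t)\|_p\lesssim2^{(l-1)j}\beta_j,\qquad l=0,1,2.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
Several ingredients are borrowed. Alternating shears with random phases go back to Pierrehumbert \cite{Pie}, and Lyapunov functions for their two-point motion are used in \cite{BCG}. Alternating shears lead to non-uniqueness in \cite{DEIJ,EL,HR,LLT}. Time reflection is taken from \cite{DEIJ}, and the passage to an autonomous field from \cite{Aiz,Dep}. Two further features are needed here. The sets $J_i$ are arbitrary, so a step may use many frequencies at once, or frequencies may be skipped. Also, different parts of the fluid perform a given step at different times, which improves $\tau_i^{-1}$ to $\tau_i^{-1/p'}$ in \eqref{Beta}.
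\end{rem}

\subsection{Separation of pairs}
We begin with a small-ball estimate that is uniform in the number of frequencies.

\begin{lem}\label{Small}
Let $\vartheta_1,\dots,\vartheta_m$ be independent and uniform on $[0,2\pi)$. Let $a,\sigma_1,\dots,\sigma_m\in\R$ and $\sigma=(\sum\sigma_j^2)^{1/2}$. Then, with an absolute constant $C_0\ge1$,
\[
\E\Big|a+\sum_j\sigma_j\cos\vartheta_j\Big|^{-1/4}\le C_0\max\{|a|,\sigma\}^{-1/4}.
\]
\end{lem}

\begin{proof}
We may assume $\sigma>0$. Put $Z=\sum\sigma_j\cos\vartheta_j$. The characteristic function of $\cos\vartheta_j$ is the Bessel function of order zero. It equals $1-\xi^2/4+O(\xi^4)$ near $0$, has modulus less than $1$ for $\xi\ne0$, and is $O(|\xi|^{-1/2})$ at infinity. Its modulus is therefore at most $(1+c\xi^2)^{-1/4}$ for some $c>0$. Thus
\[
|\E e^{\mathrm i\xi Z}|\le\prod_j(1+c\sigma_j^2\xi^2)^{-1/4}\le(1+c\sigma^2\xi^2)^{-1/4}.
\]
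Esseen's inequality \cite{Ess} gives
\[
\mathbb P(|a+Z|\le r)\lesssim r\int_{-1/r}^{1/r}|\E e^{\mathrm i\xi Z}|\dd\xi\lesssim(r/\sigma)^{1/2},
\]
whence $\E|a+Z|^{-1/3}\lesssim\sigma^{-1/3}$. This proves the lemma if $|a|\le\sigma$. If $|a|>\sigma$, then $\mathbb P(|Z|>|a|/2)\le2\sigma^2/a^2$, and H\"older's inequality yields
\[
\E|a+Z|^{-1/4}\lesssim|a|^{-1/4}+\sigma^{-1/4}(\sigma/|a|)^{1/2}\lesssim|a|^{-1/4}.\qedhere
\]
\end{proof}

Fix $A=(2C_0^2)^4$. For $x\in\R^2$, $\nu\in\{1,2\}$ and phases $\phi_{i,\nu,j}$, define
\[
\psi_{i,\nu,j}(x)=A|J_i|^{-1/2}4^{-j}\cos(2\pi2^jx_\nu+\phi_{i,\nu,j}),\qquad\Psi_{i,\nu}=\sum_{j\in J_i}\psi_{i,\nu,j}.
\]
With $\nabla^\perp=(-\partial_2,\partial_1)$, the field $\nabla^\perp\Psi_{i,\nu}$ is a shear, vertical for $\nu=1$ and horizontal for $\nu=2$. The inverse of its time-one map is $R_{i,\nu}(x)=x-\nabla^\perp\Psi_{i,\nu}(x)$. Given a starting index $i_0$, put
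\[
Y_n=R_{i_0,1}\circ R_{i_0,2}\circ\dots\circ R_{n,1}\circ R_{n,2},\qquad n\ge i_0.
\]
These maps of $\R^2$ descend to $\T^2$. We have $|\nabla^\perp\Psi_{i,\nu}|\le4\pi A2^{-i/4}$. So, whatever the phases, the shears with index at least $i$ together move a point by at most
\[
D_i=8\pi A\sum_{l\ge i}2^{-l/4}\asymp2^{-i/4}.
\]

\begin{lem}\label{Sep}
Assume that $D_{i_0}\le1/8$. Let $E\subset\T^2$ have positive measure, and let $h_n=(0,2^{-n})$. Then there are phases and a function $\theta_0\in C^\infty(\T^2)$ such that
\begin{equation}\label{NonComp}
\limsup_{n\to\infty}\|\theta_0\circ Y_n(\cdot+h_n)-\theta_0\circ Y_n\|_{L_2(E)}>0.
\end{equation}
\end{lem}

\begin{proof}
Take the phases independent and uniform, and write $V(z)=\max\{|z_1|,|z_2|\}^{-1/4}$.

\textsc{Step 1:} Fix two distinct points of $\R^2$ with difference $z$. Let $z'$ be their difference after applying $R_{i,2}$, and $z''$ their difference after then applying $R_{i,1}$. We claim that
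\begin{equation}\label{Drift}
\E V(z'')\le\tfrac12V(z)+C_0\,\delta^{-1/4},\qquad\delta=2^{-i-1}.
\end{equation}
We have $z_2'=z_2$. By the formula for a difference of sines,
\[
z_1'=z_1+\sum_{j\in J_i}\sigma_j\cos\vartheta_j,\qquad|\sigma_j|=4\pi A|J_i|^{-1/2}2^{-j}|\sin(\pi2^jz_2)|,
\]
with independent uniform $\vartheta_j$. If $|z_2|\le\delta$, then $|\sin(\pi2^jz_2)|\ge2^{j+1}|z_2|$ for all $j\le i$, and so $(\sum\sigma_j^2)^{1/2}\ge A|z_2|$. Conditionally on the phases of $R_{i,2}$, the same statements hold for the passage from $z'$ to $z''$, with the coordinates interchanged.

Suppose first that $|z_2|>\delta$. Lemma \ref{Small}, applied to the second shear, gives
\[
\E V(z'')\le\E|z_2''|^{-1/4}\le C_0|z_2|^{-1/4}\le C_0\delta^{-1/4}.
\]
Suppose next that $|z_2|\le\delta$. Then $\E|z_1'|^{-1/4}\le C_0V(z)$ by Lemma \ref{Small}. If $|z_1'|>\delta$, then $V(z'')\le\delta^{-1/4}$, because $z_1''=z_1'$. If $|z_1'|\le\delta$, then the conditional expectation of $|z_2''|^{-1/4}$ is at most $C_0(A|z_1'|)^{-1/4}$. Therefore
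\[
\E V(z'')\le C_0^2A^{-1/4}V(z)+\delta^{-1/4}.
\]
By the choice of $A$, this proves \eqref{Drift}.

\textsc{Step 2:} Put $Z_n(x)=Y_n(x+h_n)-Y_n(x)$. Apply \eqref{Drift} conditionally for $i=n,n-1,\dots,i_0$. This gives
\[
\E V(Z_n(x))\le2^{-(n-i_0+1)}2^{n/4}+C_0\sum_{i=i_0}^n2^{-(i-i_0)}2^{(i+1)/4}\le C(i_0)
\]
for all $x$ and $n$. By Fubini's theorem and Fatou's lemma, we can fix phases for which $\liminf_n\int_EV(Z_n)\dd x<\infty$. Jensen's inequality then shows that $\limsup_n\|Z_n\|_{L_2(E)}>0$.

Each coordinate of $Z_n$ is at most $2D_{i_0}+2^{-n}\le1/2$ in modulus, and $|e^{2\pi\mathrm is}-1|\ge4|s|$ for $|s|\le1/2$. Hence \eqref{NonComp} holds for one of the four functions $\cos2\pi x_\nu$, $\sin2\pi x_\nu$, $\nu=1,2$.
\end{proof}

\subsection{Time reflection}

\begin{lem}\label{Refl}
Let $v_n$ be smooth divergence-free fields on $[0,T]\times\T^2$ converging uniformly to $v$, and let $\theta^n$ be the solutions with a fixed smooth datum $\theta_0$. Suppose that $\{\theta^n(T)\}$ is not relatively compact in $L_2$. Extend $v$ by $v(t)=-v(2T-t)$ for $T<t\le2T$. Then the extended field has two bounded solutions with datum $\theta_0$ that agree on $[0,T]$ and differ at time $2T$.
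\end{lem}

\begin{proof}
Pass to a subsequence along which $\theta^n(T)$ has no strong limit point and $\theta^n$ converges weakly at every time to a solution $\theta$. Since $\|\theta^n(T)\|_2=\|\theta_0\|_2$, we have $\|\theta(T)\|_2<\|\theta_0\|_2$. One continuation to $[T,2T]$ is $\theta(2T-t)$, which ends at $\theta_0$. By Section \ref{SecTE} there is another, starting from $\theta(T)$, whose $L_2$ norm never exceeds $\|\theta(T)\|_2$.
\end{proof}

\subsection{Construction of the fields}

\begin{proof}[Proof of Theorem \ref{Constr}]
Let $\ell_i$ be the largest number of the form $2^{-m}$, $m\in\N_0$, not exceeding $i^{-N}$, and put $w_i=\ell_i/i^2$. Since $w_i$ decays polynomially and $D_i$ exponentially, we can fix $i_0$ so large that
\begin{equation}\label{i0}
\sum_{i\ge i_0}\tau_i\le\frac18,\qquad\sum_{i\ge i_0}i^{-2}\le\frac18,\qquad D_i<w_i\le\frac18\quad\text{for }i\ge i_0.
\end{equation}
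In particular,
\begin{equation}\label{Slow}
\tau_i^{-1}\le w_i^{-1}\le2^{i/4}\le2^j\qquad\text{for }j\in J_i,\quad i\ge i_0.
\end{equation}
Let $t_i=2\sum_{i_0\le l<i}\tau_l\le1/4$. Choose $0\le\eta\in C_c^\infty(0,1)$ with integral $1$, and put
\[
\eta_{i,\nu}(t)=\frac1{\tau_i}\,\eta\Big(\frac{t-t_i}{\tau_i}-\nu+1\Big).
\]
Thus $\eta_{i,1}$ is supported in the first half of $(t_i,t_{i+1})$ and $\eta_{i,2}$ in the second. Rescaling time multiplies a field by a constant, so it suffices to obtain non-uniqueness on some bounded time interval.

\textsc{Case 1:} Let $d\ge3$. On $[0,1/4]\times\T^2$ define
\[
v_n(s,y)=\sum_{i=i_0}^n\sum_{\nu=1}^2\eta_{i,\nu}(s)\nabla^\perp\Psi_{i,\nu}(y).
\]
The $i$th term is $O(i^N2^{-i/4})$, so $v_n$ converges uniformly to a continuous field $v$, which vanishes at $s=0$ and $s=1/4$. The inverse of the flow of $v_n$ at time $1/4$ is $Y_n$. Choose the phases and $\theta_0$ by Lemma \ref{Sep} with $E=\T^2$. Translations act equicontinuously on compact subsets of $L_2$, so $\{\theta_0\circ Y_n\}$ is not relatively compact, and Lemma \ref{Refl} applies.

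Extend the reflected field by zero to $1/2\le s\le1$, and continue the two solutions as constants in $s$. Their difference $W$ is a bounded solution on $[0,1]\times\T^2$ with $W(s)=0$ for $s\le1/4$ and $W(s)\ne0$ for $s\ge1/2$. Now put
\[
u(x)=\big(v(x_3,x_1,x_2),1,0,\dots,0\big),\qquad0\le x_3<1.
\]
This is a continuous divergence-free field on $\T^d$. Let $0\ne\zeta\in C_c^\infty(0,1/4)$ and
\[
\theta(t,x)=\zeta(x_3-t)\,W(x_3,x_1,x_2),\qquad0\le t\le3/4.
\]
This function is supported away from $x_3=0$ and $x_3=1$. It solves the transport equation for $u$, since $(\partial_t+\partial_3)\zeta(x_3-t)=0$. It vanishes for small $t$ and is non-zero for $t\ge1/2$. This proves (i), with the datum zero.

Let $u^j$ collect the terms that contain some $\psi_{i,\nu,j}$, together with their reflections. By \eqref{Slow}, each derivative costs at most a factor $C2^j$. So the terms with index $i$ contribute at most
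\begin{equation}\label{Size}
C\,2^{(l-1)j}\,\tau_i^{-1}|J_i|^{-1/2}
\end{equation}
to $|\nabla^lu^j|$. They are supported in a set of measure at most $4\tau_i$, and these sets are disjoint for different $i$. This gives \eqref{Blocks}.

\textsc{Case 2:} Let $d=2$. We let the time at which a step is performed depend on $x_1$. Let $\mathcal I_i$ be the family of dyadic intervals $I=[a_I,a_I+\ell_i)\subset[0,1)$. For $I\in\mathcal I_i$ choose a smooth function $\chi_I$, compactly supported in the interior of $I$, that equals $1$ at the points of $I$ at distance at least $w_i$ from its endpoints and satisfies $|\chi_I^{(l)}|\lesssim w_i^{-l}$ for $l\le3$. On $[0,2]\times\T^2$ define
\begin{equation}\label{v2}
v_n(t,x)=\sum_{i=i_0}^n\sum_{I\in\mathcal I_i}\sum_{\nu=1}^2\eta_{i,\nu}(t-a_I)\,\nabla^\perp\big(\chi_I(x_1)\Psi_{i,\nu}(x)\big).
\end{equation}
The term $(i,I)$ is supported in the strip $x_1\in I$ and in the time interval $(a_I+t_i,a_I+t_{i+1})$. If $i<i'$, $I\in\mathcal I_i$ and $I'\in\mathcal I_{i'}$, then either $I\cap I'=\emptyset$ or $I'\subset I$. In the latter case $a_{I'}\ge a_I$, so that
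\begin{equation}\label{Order}
\text{the term $(i,I)$ ends before the term $(i',I')$ starts.}
\end{equation}
In particular, the terms have disjoint supports in space-time.

By \eqref{Slow}, $v_n$ converges uniformly to a continuous field $v$, which vanishes near $t=2$. Group its terms according to $j$ as before. The pointwise bound \eqref{Size} remains valid. At a fixed time, the active intervals $I\in\mathcal I_i$ have their left endpoints in an interval of length $2\tau_i$, so their total length is at most $2\tau_i+\ell_i\le3\tau_i$. Hence \eqref{Blocks} holds for $v$ and for its reflection.

It remains to check the hypothesis of Lemma \ref{Refl}. Let
\[
E=\{x\in\T^2:\dist(x_1,\ell_i\Z)\ge2w_i\text{ for all }i\ge i_0\}.
\]
This set does not depend on the phases and is invariant under vertical translations. By \eqref{i0}, its measure is at least $1-4\sum_{i\ge i_0}i^{-2}\ge1/2$. We claim that the inverse of the flow of $v_n$ at time $2$ coincides with $Y_n$ on $E$.

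Fix $x\in E$, let $I_i\in\mathcal I_i$ contain $x_1$, and write $s_i=a_{I_i}+t_{i+1}$, $s_{i_0-1}=0$. Let $\gamma$ be the curve with $\gamma(2)=x$ that solves
\[
\dot\gamma=\sum_{i=i_0}^n\sum_{\nu=1}^2\eta_{i,\nu}(t-a_{I_i})\nabla^\perp\Psi_{i,\nu}(\gamma).
\]
By \eqref{Order} these shears act one after another, so $\gamma(0)=Y_n(x)$. For $t\ge s_n$ the curve rests at $x$, where $v_n$ vanishes. Let $s_{i-1}\le t<s_i$ with $i_0\le i\le n$. Between the times $t$ and $2$ only shears with index at least $i$ have acted, so $|\gamma(t)-x|\le D_i<w_i$. Consequently $\chi_{I_i}=1$ near $\gamma_1(t)$. By \eqref{Order}, the terms of lower index in this strip have ended, and those of higher index have not started. Thus $\dot\gamma(t)=v_n(t,\gamma(t))$ for all $t$, which proves the claim.

Choose the phases and $\theta_0$ by Lemma \ref{Sep} for this set $E$. The solutions for $v_n$ satisfy $\theta^n(2)=\theta_0\circ Y_n$ on $E=E+h_n$. By \eqref{NonComp}, $\{\theta^n(2)\}$ is not relatively compact in $L_2$. Lemma \ref{Refl} now gives (i).
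\end{proof}

\section{Optimality}

We can now prove the characterizations announced in the introduction. In each negative case the counterexample is continuous, lies in $L_\infty(0,1;X)$ for the space $X$ in question, and is autonomous if $d\ge3$.

\begin{thm}\label{OptLip}
Let $d\ge2$, $1<p\le\infty$, and let $\Omega$ be a majorant. Then
\[
\Lip^\Omega_p(\T^d)\text{ is a uniqueness space}\iff\int_0^{1/2}\frac{(r|\log r|)^{p'-1}}{\Omega(r)^{p'}}\dd r=\infty.
\]
\end{thm}

\begin{rem}
For finite $p$ the theorem applies to the Osgood modulus $\Omega(r)=r|\log r|\log|\log r|$ (for small $r$) and yields non-uniqueness. So the pointwise hypothesis \eqref{Haj} in \cite{LL,DF} cannot be replaced by its integrated form \eqref{Mod}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{OptLip}]
Sufficiency is Theorem \ref{UnLip}. Suppose that the integral converges, so that $(\lambda_k)\in\ell_{p'}$ by Lemma \ref{Discr}. Put $\mu_k=\sum_{l\ge0}2^{-|k-l|/2}\lambda_l$. Then
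\[
(\mu_k)\in\ell_{p'},\qquad\mu_k\ge\lambda_k,\qquad2^{-1/2}\le\mu_{k+1}/\mu_k\le2^{1/2}.
\]
Choose
\[
J_i=\{2^k\},\qquad\tau_i=2^{-k}\mu_k^{p'}\qquad\text{for }2^k\le i<2^{k+1}.
\]
We have $\sum\tau_i=\sum\mu_k^{p'}<\infty$ and $\tau_i\gtrsim i^{-1-p'/2}$, so Theorem \ref{Constr} provides a field $u$ for which uniqueness fails. By \eqref{Beta}, $\beta_j=0$ unless $j$ is a power of $2$, and
\[
\beta_{2^k}=2^{k/p}\big(2^{-k}\mu_k^{p'}\big)^{-1/p'}=2^k/\mu_k=:\Lambda_k\le L_k.
\]
Moreover, $2^{1/2}\le\Lambda_{k+1}/\Lambda_k\le2^{3/2}$, while $r_{k+1}/r_k\le1/4$ for $k\ge1$. Let $r_{k+1}<r\le r_k$. Then \eqref{Synth1} and summation of two geometric series give
\[
\omega_1(u(t),r)_p\lesssim r\sum_{l\le k}\Lambda_l+\sum_{l>k}r_l\Lambda_l\lesssim r\Lambda_k\le rL_k\le\Omega(r).
\]
For $1/2<r\le1$ the same bound holds because $u$ is bounded and $\Omega(r)\ge r\,\Omega(1)$. Hence $u\in L_\infty(0,1;\Lip^\Omega_p)$.
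\end{proof}

\begin{cor}
Let $d\ge2$, $1<p\le\infty$, $0<q\le\infty$ and $b>1/q$ ($b\ge0$ if $q=\infty$). Then \eqref{IntroLip} holds.
\end{cor}

\begin{proof}
If $b\le1+1/q$, apply Theorem \ref{UnLip}. Otherwise choose $1<a<b-1/q$. The majorant $\Omega_a$ violates \eqref{Op}, and $\Lip_p^{\Omega_a}\hookrightarrow\Lip^{(1,-b)}_{p,q}$ by \eqref{Sandwich}.
\end{proof}

\begin{thm}\label{OptBes}
Let $d\ge2$, $1\le p\le\infty$, $0<q\le\infty$ and $b\in\R$. If $(p,q)\ne(1,\infty)$, then
\[
B^{1,-b}_{p,q}(\T^d)\text{ is a uniqueness space}\iff b\le1+\frac1q-\frac1{\min\{2,p,q\}}.
\]
The space $B^{1,-b}_{1,\infty}(\T^d)$ is a uniqueness space if and only if $b<0$.
\end{thm}

\begin{proof}
Sufficiency is Theorem \ref{UnBes}. For necessity, by Theorem \ref{Constr} and \eqref{Synth2} it is enough to find admissible $J_i$ and $\tau_i$ such that
\begin{equation}\label{Goal}
\big((1+j)^{-b}\beta_j\big)_j\in\ell_q.
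\end{equation}
Each of the three numbers in the minimum calls for its own choice. In all three, $\sum\tau_i<\infty$ and $\tau_i\ge i^{-2}$ for large $i$. Below, $k$ is determined by $2^k\le i<2^{k+1}$.

\textsc{Case 1:} Let $\min\{2,p,q\}=q$ and $b>1$. We use one frequency in each block:
\[
J_i=\{2^k\},\qquad\tau_i=2^{-k}k^{-2}.
\]
Then $\beta_{2^k}=2^kk^{2/p'}$ and all other $\beta_j$ vanish. The non-zero terms in \eqref{Goal} decay exponentially in $k$, so \eqref{Goal} holds.

\textsc{Case 2:} Let $\min\{2,p,q\}=2$ and $b>1/2+1/q$. We use all frequencies of a block at once:
\[
J_i=\N\cap(2^{k-1},2^k],\qquad\tau_i=2^{-k}k^{-2}.
\]
For $2^{k-1}<j\le2^k$ we get
\[
\beta_j=2^kk^{2/p'}2^{-(k-1)/2}\asymp j^{1/2}(\log j)^{2/p'},
\]
and \eqref{Goal} follows.

\textsc{Case 3:} Let $\min\{2,p,q\}=p$ and $b>1/p'+1/q$. We use the frequencies one after another:
\[
J_i=\{i\},\qquad\tau_i=i^{-1}(\log i)^{-2}.
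\]
Then $\beta_j=(j\log^2j)^{1/p'}$, which gives \eqref{Goal}. If $p=1$, then $\beta_j=1$ for all large $j$. So \eqref{Goal} also holds in the remaining endpoint case $p=1$, $q=\infty$, $b=0$.
\end{proof}

\end{document}
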